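\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathfrak D}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\Ac}{\mathcal A}
\newcommand{\F}{{}_2F_1}

\title{\large\bfseries A SINGULAR MINIMIZING CONE FOR THE THIN ONE-PHASE PROBLEM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that minimizers of the thin one-phase problem, the Bernoulli problem for $(-\Delta)^s$, can have singular free boundaries. For every $s\in(0,1)$ we construct a homogeneous minimizer in $\R^{16}$ whose free boundary is a cone over a product of two spheres. It is the only minimizer with its boundary values. Hence the critical dimension of the problem is finite, and at most $16$ for all $s$.

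The proof applies the sharp fractional Hardy inequality to each angular mode, in the virtual dimension of that mode. A factorization through an Abel operator then writes the energy deficit as a sum of three nonnegative terms.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The classical one-phase problem of Alt and Caffarelli \cite{AC} consists in minimizing
\[
 \int_\Omega|\nabla v|^2+|\{v>0\}\cap\Omega|,\qquad\Omega\subset\R^N,
\]
with prescribed boundary values. The free boundary $\partial\{v>0\}$ of a minimizer is smooth when $N$ is below a critical dimension. Jerison and Savin \cite{JS} showed that this dimension is at least $5$, and De Silva and Jerison \cite{DJ} found a singular minimizing cone in $\R^7$. The recent preprint \cite{OA} shows that the value is $7$.

Caffarelli, Roquejoffre and Sire \cite{CRS} introduced the corresponding problem for the fractional Laplacian. Let $s\in(0,1)$, write $(p,z)$ for the points of $\R^{N+1}_+=\R^N\times(0,\infty)$, and let $B_R^+$ be the half-ball of radius $R$ about the origin. The \emph{thin one-phase functional} is
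\[
 \J_R[V]:=\frac1{\kappa_s}\int_{B_R^+}z^{1-2s}|\nabla V|^2\dd p\dd z+\bigl|\{|p|<R:\ V(p,0)>0\}\bigr|,
 \qquad\kappa_s:=\frac{2^{1-2s}\Gamma(1-s)}{\Gamma(s)}.
\]
Let $U\ge0$ belong to $H^1(B_R^+,z^{1-2s})$ for every $R$. A \emph{competitor} in $B_R^+$ is a function $V$ of the same class that equals $U$ outside $B_R^+$. We call $U$ a \emph{global minimizer} if $\J_R[U]\le\J_R[V]$ for all $R$ and all competitors.

Blow-ups of minimizers at free boundary points are $s$-homogeneous global minimizers, and flat free boundaries are regular \cite{DR,DSS}. Let $N_*(s)\le\infty$ be the first dimension in which an $s$-homogeneous global minimizer has a singular free boundary. De Silva and Savin \cite{DS} proved that $N_*(1/2)\ge3$. Engelstein, Kauranen, Prats, Sakellaris and Sire \cite{EKPSS} extended this to all $s$ and bounded the dimension of the singular set by $N-N_*(s)$. These results leave open whether singularities occur at all. We know of no earlier example of a singular minimizer, for any $s\in(0,1)$ and in any dimension.

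Our main result provides one for every $s$. From now on $N=16$, and
\[
 p=(x,y)\in\R^8\times\R^8,\qquad r=|p|,\qquad\xi=\frac{|x|^2-|y|^2}{r^2}\in[-1,1].
\]

\begin{theorem}[A singular minimizing cone]\label{thm:main}
Let $s\in(0,1)$. There are $b\in(0,s/3)$ and a continuous $s$-homogeneous function $U\ge0$ on $\overline{\R^{17}_+}$, depending only on $|x|$, $|y|$ and $z$, with the following properties.
\begin{enumerate}
\item[(i)] The trace $u=U(\cdot,0)$ satisfies $\{u>0\}=\{(1+b)|x|^2>(1-b)|y|^2\}$.
\item[(ii)] $U$ is a global minimizer. Moreover, $\J_R[V]>\J_R[U]$ for every $R>0$ and every competitor $V\ne U$ in $B_R^+$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Finiteness of the critical dimension]\label{cor}
For every $s\in(0,1)$ we have $N_*(s)\le16$. In every dimension $N\ge16$ there is a global minimizer whose singular set is a subspace of dimension $N-16$.
\end{corollary}

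\begin{remark}
We do not determine $N_*(s)$. The classical problem suggests the value $7$. The dimension $16$ is chosen so that all estimates can be checked by hand, uniformly in $s$.
\end{remark}

Our approach has parallels with the work of Castro and Zuniga \cite{CZ} on magnetic Hardy--trace inequalities. They absorb an angular eigenvalue into a virtual dimension, obtain a self-similar profile from an ODE, and express the deficit as a sum of nonnegative terms. We adopt their language of virtual dimensions in our study of $\J_R$, which is neither quadratic nor convex. Put $[\phi]:=\|(-\Delta)^{s/2}\phi\|_{L^2}$, and recall the associated bilinear form
\[
 [\phi_1,\phi_2]=c_s\iint\frac{(\phi_1(p)-\phi_1(p'))(\phi_2(p)-\phi_2(p'))}{|p-p'|^{16+2s}}\dd p\dd p',\qquad c_s>0.
\]
Let $\Ac$ be the class of functions $v\ge0$ on $\R^{16}$ such that $v-u$ belongs to $H^s\cap L^\infty$ and has bounded support. The \emph{deficit} of $v\in\Ac$ is
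\[
 \D[v]:=[v-u]^2+2[u,v-u]+\int_{\R^{16}}\bigl(\chi_{\{v>0\}}-\chi_{\{u>0\}}\bigr)\dd p.
\]
We call a function \emph{ordered} if it depends only on $|x|$ and $|y|$, is nondecreasing in $|x|$, and is nonincreasing in $|y|$. An ordered $v\ge0$ is nondecreasing in $\xi$ for fixed $r$. Thus it vanishes for $\xi<\eta(r)$ and is positive for $\xi>\eta(r)$, for some $\eta(r)\in[-1,1]$. We will see that it is enough to study ordered functions.

On functions of $(r,\xi)$, Lebesgue measure is $r^{15}\dd r\dd\mu(\xi)$, where $\dd\mu$ is a constant multiple of $(1-\xi^2)^3\dd\xi$. Define the Abel operator
\begin{equation}\label{eq:T}
 \T\psi:=\frac{I^s\bigl[(1+\xi)^3(1-\xi^2)^{-s/2}\psi\bigr]}{2^s(1+\xi)^3},
 \qquad I^\nu h(\xi):=\frac1{\Gamma(\nu)}\int_{-1}^\xi(\xi-\xi')^{\nu-1}h(\xi')\dd\xi'.
\end{equation}

\begin{theorem}[Deficit identity]\label{thm:deficit}
There is $G\in L^2(\mu)$ such that the oriented integral
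\begin{equation}\label{eq:sign}
 \int_{-b}^\eta(G^2-1)\dd\mu\quad\text{is nonnegative for every }\eta\in[-1,1],
\end{equation}
and such that the following holds. If $v\in\Ac$ is ordered, then for almost every $r$ there is a unique $\psi_r\in L^2(\mu)$ with $(v-u)(r,\cdot)=r^s\T\psi_r$, and
\begin{equation}\label{eq:deficit}
\begin{aligned}
 \D[v]={}&\Bigl([v-u]^2-\int_0^\infty\|\psi_r\|_{L^2(\mu)}^2\,r^{15}\dd r\Bigr)
 +\int_0^\infty\!\!\int_{\eta(r)}^1\bigl(\psi_r-G\chi_{(-1,-b)}\bigr)^2\dd\mu\;r^{15}\dd r\\
 &+\int_0^\infty\!\!\int_{-b}^{\eta(r)}(G^2-1)\dd\mu\;r^{15}\dd r.
\end{aligned}
\end{equation}
All three terms are nonnegative, and the first is positive unless $v=u$.
\end{theorem}

The first term is controlled by the sharp Hardy inequalities in the virtual dimensions $16+4j$, $j\ge0$. The operator $\T$ is useful because $\T\psi(\xi)$ involves only the values of $\psi$ to the left of $\xi$. As a result, $\psi_r$ is known exactly on the set where $v$ vanishes, although the energy is nonlocal.

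\medskip\noindent\textbf{Related work.}
The closest work on cones for this problem is that of Fern\'andez-Real and Ros-Oton \cite{FR}. They derived the stability condition and showed that axially symmetric stable cones are flat for $N\le5$. Doubly radial cones for the classical problem were studied by Hong \cite{Hong}.

For the fractional perimeter, doubly radial cones were constructed by D\'avila, del Pino and Wei \cite{DPW}, and singular minimizers were found only very recently. Novaga and Paolini \cite{NP} proved that the Simons cone is minimizing for $s$ near $1$, del Pino and Wei \cite{PW} proved this for all $s$, and Palatucci \cite{Pal} gave an example in $\R^7$. Those results concern a different functional. A general way to prove minimality there is Cabr\'e's calibration \cite{Cab}, which starts from a foliation by sub- and supersolutions. We do not construct such a foliation.

Several of our tools are classical. The sharp fractional Hardy constant is due to Herbst \cite{Her}, and its value on each spherical harmonic to Yafaev \cite{Yaf}. The use of a one-sided factor such as $\T$ is the idea behind the Wiener--Hopf method, and the factor itself comes from Bateman's integral for Jacobi polynomials \cite{AF}. For sphero-conal coordinates with power weights see \cite{Vol}, and for polarization see \cite{BS}.

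Section~\ref{sec:pre} contains the Hardy inequality we need and a computation of means. Section~\ref{sec:ode} separates variables, and Section~\ref{sec:profile} constructs $U$. In Section~\ref{sec:G} we define $G$ and prove \eqref{eq:sign}. The results above are proved in Section~\ref{sec:proof}. The appendix lists the special function identities used.

\section{Preliminaries}\label{sec:pre}

By \cite{Her}, the sharp constant in $[\phi]^2\ge H_s(D)\int_{\R^D}|p|^{-2s}\phi^2$, for $D>2s$, is
\[
 H_s(D)=4^s\,\Gamma\bigl(\tfrac{D+2s}4\bigr)^2\big/\,\Gamma\bigl(\tfrac{D-2s}4\bigr)^2.
\]
Modes belonging to spherical harmonics of different degrees are orthogonal for $[\cdot,\cdot]$. On a mode of degree $l$ the constant improves to $H_s(D+2l)$ \cite{Yaf}, because Bochner's relation identifies that mode with the radial functions in dimension $D+2l$.

\begin{lemma}[Hardy inequality in factorized form]\label{lem:hardy}
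\begin{enumerate}
\item[(i)] $\T$ is continuous from $L^2(\mu)$ to $L^1_{\rm loc}(-1,1)$. If $\T\psi=0$ a.e.\ on $(-1,\eta)$, then $\psi=0$ a.e.\ on $(-1,\eta)$.
\item[(ii)] Let $\phi\in H^s(\R^{16})$ depend only on $(r,\xi)$. Then for a.e.\ $r$ we have $\phi(r,\cdot)=r^s\T\psi_r$ with $\psi_r\in L^2(\mu)$, and
\[
 \int_0^\infty\|\psi_r\|_{L^2(\mu)}^2\,r^{15}\dd r\le[\phi]^2,
\]
with strict inequality unless $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta<1$, the Cauchy--Schwarz inequality bounds the $L^1(-1,\eta)$ norm of $(1+\xi)^3(1-\xi^2)^{-s/2}\psi$ by $C_\eta\|\psi\|_{L^2(\mu)}$. The operator $I^s$ is bounded on $L^1(-1,\eta)$, and it is injective there because $I^{1-s}I^s=I^1$. This gives (i).

Let $Y_j$ be the Jacobi polynomial $P_j^{(3,3)}$, normalized in $L^2(\mu)$. As a function on $\mathbb S^{15}$, it is a spherical harmonic of degree $2j$. By \eqref{eq:bateman},
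\[
 P_j^{(3,3)}=\T\Bigl[2^s\frac{\Gamma(j+4)}{\Gamma(j+4-s)}\Bigl(\frac{1-\xi}{1+\xi}\Bigr)^{s/2}P_j^{(3+s,3-s)}\Bigr].
\]
The functions in brackets are mutually orthogonal in $L^2(\mu)$. Hence, by \eqref{eq:norm}, $Y_j=\T\Psi_j$ for an orthogonal family $(\Psi_j)$ with
\[
 \|\Psi_j\|_{L^2(\mu)}^2=d_j:=4^s\,\frac{\Gamma(j+4+s)}{\Gamma(j+4-s)}.
\]
The function $a\mapsto\log\Gamma(a+s)-\log\Gamma(a)$ is strictly concave, since the trigamma function decreases. Comparing its values at $j+4-s$ and $j+4$ with its value at the midpoint gives $d_j<H_s(16+4j)$.

Expand $\phi=r^s\sum_j\phi_j(r)Y_j$. Then
\[
 [\phi]^2\ge\sum_jH_s(16+4j)\int_0^\infty\phi_j^2\,r^{15}\dd r\ge\sum_jd_j\int_0^\infty\phi_j^2\,r^{15}\dd r,
\]
and the second inequality is strict unless $\phi=0$. So $\psi_r:=\sum_j\phi_j(r)\Psi_j$ converges in $L^2(\mu)$ for a.e.\ $r$, and (ii) follows from the continuity of $\T$.
\end{proof}

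We will often use Chebyshev's inequality in the following form: multiplying a density on $(0,1)$ by a nondecreasing factor does not lower its mean. For $\sigma\in(-1,1)$ and $\lambda>0$, let $m_\sigma(\lambda)$ be the mean of the density proportional to $\tau^\sigma\omega_\lambda(\tau)$ on $(0,1)$, where
\[
 \omega_\lambda(\tau):=(1-\tau)^3(1+\lambda\tau)^3.
\]
We also set
\[
 k_\sigma:=4+\frac\sigma4,\quad\lambda_\sigma:=\frac{3+\sigma}{3-\sigma},\quad
 e(\sigma):=k_\sigma\Bigl(-\frac\sigma3+\Bigl(1+\frac\sigma3\Bigr)m_\sigma(\lambda_\sigma)\Bigr),\quad\vartheta:=\frac{9-s}8.
\]

\begin{lemma}[Weighted means]\label{lem:means}
The function $m_\sigma$ is nondecreasing, and
\[
 m_0(1)=\tfrac{35}{128},\qquad k_s\,m_s(\lambda_s)\le(1+s)\vartheta,\qquad e(s)<e(-s).
\]
\end{lemma}

\begin{proof}
Monotonicity holds because $\omega_{\lambda'}/\omega_\lambda$ increases for $\lambda'>\lambda$. Write $(3-\sigma)(1+\lambda_\sigma\tau)=(3-\sigma)(1-\tau)+6\tau$ and expand the cube. The density becomes a mixture of four beta densities, with means $(1+\sigma+j)/(8+\sigma)$, $0\le j\le3$, and weights proportional to
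\[
 5(3-\sigma)^3,\quad15(1+\sigma)(3-\sigma)^2,\quad18(1+\sigma)(2+\sigma)(3-\sigma),\quad9(1+\sigma)(2+\sigma)(3+\sigma).
\]
Summing, we find
\[
 m_\sigma(\lambda_\sigma)=\frac{(1+\sigma)S(\sigma)}{Q(\sigma)},\qquad e(\sigma)=\frac{P(\sigma)}{12\,Q(\sigma)},
\]
where
\begin{align*}
 S(\sigma)&=945+216\sigma+30\sigma^2+\sigma^3,\\
 Q(\sigma)&=3456+1512\sigma+327\sigma^2+32\sigma^3+\sigma^4,\\
 P(\sigma)&=45360+18387\sigma+7164\sigma^2+579\sigma^3+44\sigma^4+2\sigma^5.
\end{align*}
Taking $\sigma=0$ gives $m_0(1)$. The second assertion follows from
\[
 (9-s)Q(s)-2(16+s)S(s)=864+1350s+39s^2-131s^3-25s^4-s^5>0.
\]
In terms of even and odd parts at $\sigma=s$, the third assertion says that $P_{\rm odd}/P_{\rm even}<Q_{\rm odd}/Q_{\rm even}$. Comparing coefficients gives $P_{\rm odd}<0.406\,sP_{\rm even}$, whereas
$Q_{\rm odd}-0.406\,sQ_{\rm even}\ge s(108-101s^2-s^4)>0$.
\end{proof}

\section{Reduction to an ODE}\label{sec:ode}

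Here we look for $s$-homogeneous solutions of
\begin{equation}\label{eq:ext}
 \operatorname{div}(z^{1-2s}\nabla U)=0\quad\text{in }\R^{17}_+
\end{equation}
that vanish on $\{z=0,\ \xi\le-b\}$, for a given $b\in[0,1/3]$.

\subsection{Sphero-conal reduction}
Let $\rho^2=r^2+z^2$. Define $\xi_-\in[-1,-b]$ and $\xi_+\in[-b,1]$ by the following identity of polynomials in $a$:
\begin{equation}\label{eq:roots}
 \bigl(|x|^2(a-1)+|y|^2(a+1)\bigr)(a+b)+z^2(a^2-1)=\rho^2(a-\xi_-)(a-\xi_+).
\end{equation}
Put $t_\pm:=|\xi_\pm+b|$. Taking $a=-1$, $1$ and $-b$ gives
\begin{equation}\label{eq:coords}
 \frac{|x|^2}{\rho^2}=\frac{(1+\xi_-)(1+\xi_+)}{2(1-b)},\quad
 \frac{|y|^2}{\rho^2}=\frac{(1-\xi_-)(1-\xi_+)}{2(1+b)},\quad
 \frac{z^2}{\rho^2}=\frac{t_+t_-}{1-b^2}.
\end{equation}
Taking $a=\xi$ shows that $\xi_-\le\xi\le\xi_+$. On $\{z=0\}$ the two roots are $\xi$ and $-b$. For $z>0$ they are distinct, and hence real analytic in $(p,z)$.

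In these coordinates, the metric of the unit sphere in the variables $(|x|,|y|,z)$ is
\begin{equation}\label{eq:metric}
 \frac{t_++t_-}4\sum_\pm\frac{\dd\xi_\pm^2}{(1-\xi_\pm^2)\,t_\pm}.
\end{equation}
Its area element, multiplied by $|x|^7|y|^7z^{1-2s}$, is a constant times
\begin{equation}\label{eq:area}
 (t_++t_-)\prod_\pm(1-\xi_\pm^2)^3\,t_\pm^{-s}\dd\xi_\pm.
\end{equation}
The angular part of \eqref{eq:ext} is therefore $4(\xi_+-\xi_-)^{-1}(\mathcal H_{\xi_+}-\mathcal H_{\xi_-})$, where
\[
 \mathcal H_a=(1-a^2)(a+b)\,\partial_a^2+\bigl((1-s)(1-a^2)-8a(a+b)\bigr)\partial_a.
\]
On $\rho^s$ the radial part produces the factor $s(16-s)=4sk_{-s}$. Consequently $\rho^sg_+(\xi_+)g_-(\xi_-)$ solves \eqref{eq:ext} if, for one and the same constant $E$,
\begin{equation}\label{eq:heun}
 \mathcal H_ag_\pm=-s(k_{-s}a+E)g_\pm.
\end{equation}

\subsection{A single equation for both factors}
Write $g_+(a)=(a+b)^sC_+(a)$ and $g_-(a)=C_-(-a)$. Both equations \eqref{eq:heun} then take the form
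\begin{equation}\label{eq:ode}
 (\mathsf pC')'=\sigma(k_\sigma a-E)\,\mathsf wC\quad\text{on }(c,1),\qquad
 \mathsf w=(1-a^2)^3t^\sigma,\quad\mathsf p=(1-a^2)^4t^{1+\sigma},
\end{equation}
with $t=a-c$. The parameters are $(\sigma,c)=(s,-b)$ for $C_+$ and $(\sigma,c)=(-s,b)$ for $C_-$. On $(c,1)$ we also use
\begin{equation}\label{eq:var}
 \tau=\frac t{1-c},\qquad\lambda=\frac{1-c}{1+c},\qquad\zeta=\frac t{1+c}=\lambda\tau.
\end{equation}
Then $1+a=(1+c)(1+\zeta)$ and $1-a=(1-c)(1-\tau)$, so $(1-a^2)^3\dd a$ is a multiple of $\omega_\lambda\dd\tau$.

\section{The self-similar profile}\label{sec:profile}

We now solve \eqref{eq:ode}, estimate its solutions, and choose $b$ so that the two values of $E$ agree.

\begin{lemma}[Positive solutions]\label{lem:exist}
Let $\sigma=\pm s$ and $|c|\le1/3$. There is a number $E=E_\sigma(c)$, continuous in $c$, for which \eqref{eq:ode} has a solution $C$ that is positive and analytic on $[c,1]$, with $C(c)=1$. The function $\ell:=-C'/(\sigma C)$ is nonnegative. If $\bar\tau$ is the mean of the density proportional to $\tau^\sigma\omega_\lambda C$, then
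\begin{equation}\label{eq:E}
 E=k_\sigma\bigl(c+(1-c)\bar\tau\bigr),\qquad(1+\sigma)(1+c)\,\ell(c)=k_\sigma\bar\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma E$ be the infimum of $\int(\mathsf pC'^2+\sigma k_\sigma a\,\mathsf wC^2)\big/\int\mathsf wC^2$ over the closure of the polynomials in the form norm. In the variable $\tau$, the weights $\mathsf w$ and $\mathsf p$ are the Jacobi weights $\tau^\sigma(1-\tau)^3$ and $\tau^{1+\sigma}(1-\tau)^4$ times positive continuous functions of $(c,\tau)$. The Jacobi operator has compact resolvent. Hence the infimum is continuous in $c$ and is attained at some $C\ge0$.

This minimizer solves \eqref{eq:ode}, with $\mathsf pC'\to0$ at both endpoints. The endpoints are regular singular points, with exponents $\{0,-\sigma\}$ at $c$ and $\{0,-3\}$ at $1$. At each of them the boundary condition selects the analytic solution of exponent $0$. Thus $C$ is analytic and does not vanish at the endpoints. An interior zero would be a double zero, which is impossible.

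Integrating \eqref{eq:ode} over $(c,1)$ gives the first identity in \eqref{eq:E}. Dividing \eqref{eq:ode} by $\mathsf w$ and letting $a\to c$ gives the second. Finally, $\mathsf pC\ell$ vanishes at both endpoints and has derivative $(E-k_\sigma a)\mathsf wC$, so it is nonnegative.
\end{proof}

\begin{lemma}[Bounds on the profiles]\label{lem:bounds}
Let $0\le b\le s/3$, and let $C_+$ and $C_-$ be the solutions of Lemma~\ref{lem:exist} for $(\sigma,c)=(s,-b)$ and $(-s,b)$.
\begin{enumerate}
\item[(i)] The functions $(1+a)^{s\vartheta}C_+$ and $(1+a)^{-s/2}t^sC_+$ are nondecreasing.
\item[(ii)] The function $t^{-s}C_-$ is nonincreasing, and $C_-\le1+\frac{11}{10}\frac s{1-s}\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tilde\ell\in C^1[c,1]$ put $\tilde C=\exp(-\sigma\int_c^a\tilde\ell)$ and
\[
 \mathcal N[\tilde\ell]:=(1-a^2)t\,(\tilde\ell'-\sigma\tilde\ell^2)+\bigl((1+\sigma)(1-a^2)-8at\bigr)\tilde\ell+k_\sigma a-E.
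\]
Equation \eqref{eq:ode} reads $\mathcal N[\ell]=0$, and therefore
\[
 \bigl(\mathsf pC\tilde C(\tilde\ell-\ell)\bigr)'=\mathsf wC\tilde C\,\mathcal N[\tilde\ell].
\]
The quantity being differentiated vanishes at both endpoints. So $\ell\le\tilde\ell$ whenever $\mathcal N[\tilde\ell]$ is nonnegative on an initial part of $[c,1]$ and nonpositive on the rest.

\emph{Proof of (i).} Take $\tilde\ell=\vartheta/(1+a)$. Since $C_+$ is nonincreasing and $\lambda\le\lambda_s$, we have $\bar\tau\le m_s(\lambda_s)$. Then \eqref{eq:E} and Lemma~\ref{lem:means} give $\ell(c)\le\tilde\ell(c)$, that is, $\mathcal N[\tilde\ell](c)\ge0$. Moreover, $\mathcal N[\tilde\ell]$ is an affine function of $a$ minus $2(1+c)\vartheta(3-s\vartheta)/(1+a)$, so it is concave. Hence $\ell\le\vartheta/(1+a)$, which is the first assertion. The second amounts to $1/t\ge\ell+1/(2(1+a))$, and follows from
\[
 \Bigl(\vartheta+\frac12\Bigr)\frac t{1+a}\le\frac{13-s}8\cdot\frac{3+s}6\le1.
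\]

\emph{Proof of (ii).} Take $\tilde\ell=1/(t+t_0)$ with $t_0=1/\ell(c)$, so that $\mathcal N[\tilde\ell](c)=0$. Then, for some constant $a_1$,
\[
 \frac{(t+t_0)^2}t\,\mathcal N[\tilde\ell]=a_1-\Bigl(\bigl(1-\tfrac s2\bigr)t_0+(8-k_{-s})b+E\Bigr)t-(8-k_{-s})t^2.
\]
By \eqref{eq:E}, $E>0$, so the right-hand side decreases in $t$. Hence $\ell\le1/(t+t_0)$. It follows that $t^{-s}C_-$ is nonincreasing, and so $\bar\tau\le m_0(\lambda)\le m_0(1)$. It also follows that
\[
 C_-\le(1+\ell(c)t)^s\le1+s\,\ell(c)t=1+\frac s{1-s}k_{-s}\bar\tau\,\zeta,
\]
where $k_{-s}\bar\tau\le35/32<11/10$.
\end{proof}

\begin{lemma}[Choice of the aperture]\label{lem:aperture}
There is $b\in(0,s/3)$ with $E_s(-b)=E_{-s}(b)$.
\end{lemma}

\begin{proof}
For $b=0$ we use that $t^sC_+$ is nondecreasing and $t^{-s}C_-$ is nonincreasing. By \eqref{eq:E},
\[
 E_s(0)\ge k_sm_0(1)>k_{-s}m_0(1)\ge E_{-s}(0).
\]
For $b=s/3$ we use that $C_+$ is nonincreasing and $C_-$ is nondecreasing. By \eqref{eq:E} and Lemma~\ref{lem:means},
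\[
 E_s(-s/3)\le e(s)<e(-s)\le E_{-s}(s/3).
\]
The claim follows by continuity.
\end{proof}

Fix such a $b$ for the rest of the paper, and define
\begin{equation}\label{eq:U}
 U:=\Lambda^{-1}\rho^s\,t_+^s\,C_+(\xi_+)\,C_-(-\xi_-),\qquad\Lambda:=2^s\,\Gamma(1+s)(1-b^2)^{s/2}.
\end{equation}
This function is continuous on the closed half-space and analytic for $z>0$. By Section~\ref{sec:ode} it solves \eqref{eq:ext} where $|x||y|\ne0$, and by continuity everywhere. Its trace is
\[
 u=r^sA(\xi),\qquad A(\xi):=\Lambda^{-1}(\xi+b)^s\,C_+(\xi)\,\chi_{\{\xi>-b\}}.
\]
Its flux through the contact set will be given by
\[
 f:=r^{-s}F(\xi),\qquad F(\xi):=\frac{2^s(1-b^2)^{s/2}}{\Gamma(1-s)}\,|\xi+b|^{-s}\,C_-(-\xi)\,\chi_{\{\xi<-b\}}.
\]
Note that $f\in L^1_{\rm loc}(\R^{16})$.

\begin{proposition}[The cone and its flux]\label{prop:U}
The trace $u$ is ordered, and $U\in H^1(B_R^+,z^{1-2s})$ for every $R$. Moreover,
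\begin{equation}\label{eq:flux}
 \frac1{\kappa_s}\int z^{1-2s}\nabla U\cdot\nabla\Phi=-\int f\,\Phi(\cdot,0),\qquad[u,\phi]=-\int f\phi,
\end{equation}
for all $\Phi\in H^1(\R^{17}_+,z^{1-2s})$ and $\phi\in H^s(\R^{16})$ that are bounded and have bounded support.
\end{proposition}

\begin{proof}
We have $u=(2|x|^2)^{s/2}(1+\xi)^{-s/2}A(\xi)$, and $\xi$ is ordered. So $u$ is ordered by Lemma~\ref{lem:bounds}(i). By \eqref{eq:metric} and \eqref{eq:area}, the weighted energy density on the unit sphere is $O(t_+^{s-1}t_-^{-s})\dd\xi_+\dd\xi_-$. This is integrable, and homogeneity gives $U\in H^1(B_R^+,z^{1-2s})$.

Differentiating \eqref{eq:roots} gives $|\partial_z\xi_\pm|\le2z\rho^{-2}(t_++t_-)^{-1}$. Together with \eqref{eq:coords} and $\xi_-\le\xi\le\xi_+$, this yields
\[
 |z^{1-2s}\partial_zU|\le C\rho^{-s}\frac{t_-^{1-s}}{t_++t_-}\le Cr^{-s}|\xi+b|^{-s}.
\]
If $\xi>-b$, the middle expression tends to $0$ as $z\to0$. If $\xi<-b$, we insert $t_+^s=z^{2s}(1-b^2)^s\rho^{-2s}t_-^{-s}$ in \eqref{eq:U}. Then $U$ is $z^{2s}$ times a smooth function, and $z^{1-2s}\partial_zU\to\kappa_sf$, because $2s/\kappa_s=4^s\Gamma(1+s)/\Gamma(1-s)$. By dominated convergence, $z^{1-2s}\partial_zU\to\kappa_sf$ in $L^1_{\rm loc}(\R^{16})$. Integration by parts on $\{z>\varepsilon\}$ now gives the first identity for smooth $\Phi$.

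Next let $\phi\in C_c^\infty(\R^{16})$, and let $\Phi$ be its Caffarelli--Silvestre extension \cite{CS}. Then $z^{1-2s}\partial_z\Phi\to-\kappa_s(-\Delta)^s\phi$ locally uniformly, and $|\Phi|+\rho|\partial_\rho\Phi|=O(\rho^{-16})$. Apply Green's formula to $U$ and $\Phi$ on $B_R^+\cap\{z>\varepsilon\}$. The spherical part of the boundary contributes $O(R^{-s})$. Letting $\varepsilon\to0$ and then $R\to\infty$ gives $[u,\phi]=\int u\,(-\Delta)^s\phi=-\int f\phi$.

Since $u\in H^s_{\rm loc}$ and $u=O(r^s)$, the double integral $[u,\phi]$ converges absolutely. It is also continuous in $\phi\in H^s$ when the supports stay bounded. Both identities thus extend to the stated classes by uniformly bounded smooth approximation.
\end{proof}

\section{The calibrating function}\label{sec:G}

This section contains the definition of $G$ and the proof of \eqref{eq:sign}. For $\xi>-b$ we use the variables \eqref{eq:var} with $a=\xi$ and $c=-b$, and set
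\begin{equation}\label{eq:G+}
 G:=\frac{[(1-\tau)(1+\zeta)]^{s/2}}{\Gamma(1+s)(1+\zeta)^3}\,D^s\bigl[\zeta^s(1+\zeta)^3C_+\bigr],
 \qquad D^sh(\zeta):=\int_0^\zeta\frac{h'(\zeta')\dd\zeta'}{\Gamma(1-s)(\zeta-\zeta')^s}.
\end{equation}
For $\xi<-b$ we use them with $a=-\xi$ and $c=b$, and set
\begin{equation}\label{eq:G-}
 G:=[(1-\tau)(1+\zeta)]^{-s/2}\int_0^1\Bigl(\frac{1+\zeta w}{1+\zeta}\Bigr)^3C_-(b+tw)\dd\beta_{1-s,s}(w).
\end{equation}
Here $\beta_{i,j}$ is the probability measure on $(0,1)$ proportional to $w^{i-1}(1-w)^{j-1}\dd w$. The function $G$ is bounded on $(-b,1)$ and is $O((1+\xi)^{-s/2})$ on $(-1,-b)$, so $G\in L^2(\mu)$.

\begin{lemma}[Abel representation of trace and flux]\label{lem:abel}
For every $\psi\in L^2(\mu)$,
\[
 A=\T\bigl(G\chi_{(-b,1)}\bigr),\qquad\int_{-1}^1F\,\T\psi\dd\mu=\int_{-1}^{-b}G\psi\dd\mu.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:G+} and the choice of $\Lambda$,
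\[
 2^{-s}(1+\xi)^3(1-\xi^2)^{-s/2}G\chi_{(-b,1)}=I^{1-s}\bigl[((1+\xi)^3A)'\bigr].
\]
Applying $I^s$ gives the first identity. For $\psi\ge0$, Tonelli's theorem shows that $\int F\,\T\psi\dd\mu$ is the $\mu$-integral over $(-1,-b)$ of $\psi$ times
\[
 \frac{(1-\xi^2)^{-s/2}}{2^s\,\Gamma(s)(1-\xi)^3}\int_\xi^{-b}(\xi'-\xi)^{s-1}(1-\xi')^3F(\xi')\dd\xi'.
\]
The substitution $\xi'=-b-tw$ turns this into \eqref{eq:G-}. The case of general $\psi$ follows by linearity.
\end{proof}

\subsection{Inside the positivity set}

\begin{proposition}\label{prop:in}
We have $\int_{-b}^\eta(G^2-1)\dd\mu\ge0$ for all $\eta\in[-b,1]$.
\end{proposition}

\begin{proof}
Here $\lambda\in[1,2]$, so $\zeta\le2$ and $q:=\zeta/(1+\zeta)\le2/3$.

\emph{A pointwise bound.} Put
\[
 \gamma:=3-s\vartheta=2+\tfrac18(1-s)(8-s)\in[2,3].
\]
By Lemma~\ref{lem:bounds}(i), $\zeta^s(1+\zeta)^3C_+$ equals $\zeta^s(1+\zeta)^\gamma$ times a nondecreasing function with value $1$ at $\zeta=0$. Its derivative is therefore at least that of $\zeta^s(1+\zeta)^\gamma$. By \eqref{eq:frac},
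\[
 G\ge[(1-\tau)(1+\zeta)]^{s/2}(1+\zeta)^{-s\vartheta}\,\F(-\gamma,-s;1;q).
\]
We have $\gamma/(1+\gamma q)\ge\gamma/3\ge(\gamma-1)/2$. So \eqref{eq:euler} and two applications of Bernoulli's inequality give
\[
 \frac1{\gamma s}\frac{\mathrm d}{\mathrm dq}\F(-\gamma,-s;1;q)\ge1-(1-s)\frac{\gamma-1}2q\ge1-(1-s)\frac{\gamma q}{1+\gamma q}\ge(1+\gamma q)^{s-1}.
\]
Hence $\F(-\gamma,-s;1;q)\ge(1+\gamma q)^s$. Since $\gamma-2\ge\frac78(1-s)$ and $1+3\zeta\le7$, we also have
\[
 \frac{1+\gamma q}{1+2q}=1+\frac{(\gamma-2)\zeta}{1+3\zeta}\ge1+\frac{1-s}8\zeta\ge(1+\zeta)^{\vartheta-1}.
\]
Combining these bounds, $G^2\ge e^{sL}\ge1+sL$, where
\[
 L:=\log\frac{(1-\tau)(1+3\zeta)^2}{(1+\zeta)^3}=\log\Bigl(1-\frac{1+\lambda}\lambda q\Bigr)+2\log(1+2q).
\]
As a function of $q$, $L$ is concave and vanishes at $0$. So it is first nonnegative and then nonpositive, and it suffices to prove that $\int_0^1L\,\omega_\lambda\dd\tau\ge0$.

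\emph{The total integral.} For $0\le\zeta\le2$, the inequality $\log h\ge2(h-1)/(h+1)$, valid for $h\ge1$, gives
\[
 (1+\zeta)^3\log\frac{(1+3\zeta)^2}{(1+\zeta)^3}\ge\frac{2(1+\zeta)^3(3\zeta+6\zeta^2-\zeta^3)}{2+9\zeta+12\zeta^2+\zeta^3}\ge3\zeta+\frac32\zeta^2.
\]
The last step reduces to $5+30\zeta+9\zeta^2-4\zeta^3\ge0$. For $j=0,1,2,3$,
\begin{align*}
 \int_0^1\tau^j(1-\tau)^3\dd\tau&=\tfrac14,\ \tfrac1{20},\ \tfrac1{60},\ \tfrac1{140},\\
 -\int_0^1\tau^j(1-\tau)^3\log(1-\tau)\dd\tau&=\tfrac1{16},\ \tfrac9{400},\ \tfrac{37}{3600},\ \tfrac{319}{58800}.
\end{align*}
Therefore
\[
 \int_0^1L\,\omega_\lambda\dd\tau\ge-\frac1{16}+\frac{33}{400}\lambda-\frac7{1200}\lambda^2-\frac{319}{58800}\lambda^3.
\]
The right-hand side is concave on $[1,2]$. It exceeds $0.008$ at $\lambda=1$ and $0.03$ at $\lambda=2$, so it is positive on the whole interval.
\end{proof}

\subsection{Inside the contact set}

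\begin{proposition}\label{prop:out}
We have $\int_\eta^{-b}(G^2-1)\dd\mu\le0$ for all $\eta\in[-1,-b]$.
\end{proposition}

\begin{proof}
Here $\lambda\in[1/2,1]$, and $1-s\le1-3b=(4\lambda-2)/(1+\lambda)$. Put
\[
 X:=\frac1{(1-\tau)(1+\zeta)},\qquad Z:=(1+\zeta)^{-3}+\frac{11}{10}\zeta,\qquad\delta:=\frac7{16}(1-s).
\]
Then $X\ge1$, and $Z\ge\min_{\zeta\ge0}\bigl((1+\zeta)^{-3}+\zeta\bigr)=4\cdot3^{-3/4}-1>3/4$.

\emph{A pointwise bound.} The cube in \eqref{eq:G-} is at most $1$. By convexity in $w$, it is also at most $w+(1-w)(1+\zeta)^{-3}$. Since $\beta_{1-s,s}$ has mean $1-s$, Lemma~\ref{lem:bounds}(ii) gives $0\le G\le X^{s/2}(1-s+sZ)$. Hence
\[
 G^2\le(1-s+sX)(1-s+sZ^2)=1+s(XZ^2-1)+s(1-s)(X-1)(1-Z^2).
\]
So $G^2-1\le sM$, where $M:=XZ^2-1+\delta(X-1)$. The function
\[
 M/X=Z^2+\delta-(1+\delta)(1-\tau)(1+\lambda\tau)
\]
is convex in $\tau$ and vanishes at $0$. Thus $M$ is first nonpositive and then nonnegative, and it suffices to prove that $\int_0^1M\omega_\lambda\dd\tau\le0$.

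\emph{The total integral.} Direct integration gives
\[
 \int_0^1\omega_\lambda=\frac14+\frac{3\lambda}{20}+\frac{\lambda^2}{20}+\frac{\lambda^3}{140},\qquad
 \int_0^1(X-1)\omega_\lambda=\frac1{12}+\frac{\lambda-\lambda^2}{60}-\frac{\lambda^3}{140}\le\frac7{80}.
\]
Also,
\[
 XZ^2\omega_\lambda=(1-\tau)^2\Bigl[(1+\zeta)^{-4}+\frac{11}5\frac\zeta{1+\zeta}+\frac{121}{100}\zeta^2(1+\zeta)^2\Bigr].
\]
We use $\zeta/(1+\zeta)\le(1+16\zeta)/25$ and $\frac7{16}\cdot\frac7{80}<\frac1{25}$ to obtain
\begin{align*}
 \int_0^1M\omega_\lambda\le{}&\frac1{3(1+\lambda)}+\frac{11(1+4\lambda)}{375}+\frac{121}{100}\Bigl(\frac{\lambda^2+\lambda^3}{30}+\frac{\lambda^4}{105}\Bigr)+\frac{4\lambda-2}{25(1+\lambda)}\\
 &-\Bigl(\frac14+\frac{3\lambda}{20}+\frac{\lambda^2}{20}+\frac{\lambda^3}{140}\Bigr).
\end{align*}
The right-hand side equals $7/(75(1+\lambda))$ plus a quartic. The coefficients of $\lambda^2$, $\lambda^3$ and $\lambda^4$ in this quartic exceed $-0.01$, $0.03$ and $0$, respectively. So the right-hand side is convex on $[1/2,1]$. It is less than $-0.012$ at $\lambda=1/2$ and less than $-0.011$ at $\lambda=1$, and hence it is negative on the whole interval.
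\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:deficit}}\label{sec:proof}

\subsection{The deficit identity}

\begin{proof}[Proof of Theorem~\ref{thm:deficit}]
Propositions~\ref{prop:in} and \ref{prop:out} give \eqref{eq:sign}. Let $v\in\Ac$ be ordered, and let $\psi_r$ be given by Lemma~\ref{lem:hardy} for $\phi=v-u$. By \eqref{eq:flux} and Lemma~\ref{lem:abel}, $\D[v]$ equals the first term of \eqref{eq:deficit} plus $\int_0^\infty W(r)\,r^{15}\dd r$, where
\[
 W(r):=\int_{-1}^1\psi_r^2\dd\mu-2\int_{-1}^{-b}G\psi_r\dd\mu-\int_{-b}^{\eta(r)}\dd\mu.
\]
Completing the square,
\[
 W(r)=\int_{-1}^1\bigl(\psi_r-G\chi_{(-1,-b)}\bigr)^2\dd\mu-\int_{-1}^{-b}G^2\dd\mu-\int_{-b}^{\eta(r)}\dd\mu.
\]
By Lemma~\ref{lem:abel}, $r^{-s}v(r,\cdot)=\T(\psi_r+G\chi_{(-b,1)})$, and this function vanishes on $(-1,\eta(r))$. Lemma~\ref{lem:hardy}(i) then shows that
\[
 \psi_r-G\chi_{(-1,-b)}=-G\quad\text{a.e.\ on }(-1,\eta(r)).
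\]
Consequently
\[
 W(r)=\int_{\eta(r)}^1\bigl(\psi_r-G\chi_{(-1,-b)}\bigr)^2\dd\mu+\int_{-b}^{\eta(r)}(G^2-1)\dd\mu,
\]
which proves \eqref{eq:deficit}. The assertions on the signs follow from Lemma~\ref{lem:hardy}(ii) and \eqref{eq:sign}.
\end{proof}

\subsection{General competitors}

\begin{proposition}[Positivity of the deficit]\label{prop:general}
We have $\D[v]>0$ for every $v\in\Ac$ with $v\ne u$.
\end{proposition}

\begin{proof}
For $K>0$ set
\[
 \underline v:=u\chi_{\{|x|>K\}},\qquad\overline v:=\max\{u,K\chi_{\{|y|<K\}}\},\qquad
 \Ac_K:=\{v\in\Ac:\ \underline v\le v\le\overline v\}.
\]
The functions $\underline v$ and $\overline v$ are ordered, and they agree with $u$ outside a bounded set. Each $\Ac_K$ contains $u$, and $\Ac=\bigcup_K\Ac_K$. Since $\D[u]=0$, it suffices to show that $u$ is the unique minimizer of $\D$ in $\Ac_K$.

\emph{Extreme minimizers.} On $\Ac_K$ the functions $v-u$ are uniformly bounded and are supported in a fixed ball. By \eqref{eq:flux}, $\D[v]\ge[v-u]^2-C_K$. Rellich's theorem and lower semicontinuity show that minimizers exist, and that the corresponding functions $v-u$ form a compact subset of $L^1$.

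Let $\mathcal E_B[v]$ be the double integral defining $[v,v]$, restricted to $B\times B$, plus $|\{v>0\}\cap B|$. For balls $B$ with any fixed center,
\begin{equation}\label{eq:limit}
 \D[v]=\lim_{B\uparrow\R^{16}}\bigl(\mathcal E_B[v]-\mathcal E_B[u]\bigr).
\end{equation}
This gives $\D[\min\{v,w\}]+\D[\max\{v,w\}]\le\D[v]+\D[w]$. Hence the minimum and the maximum of two minimizers are minimizers. It follows that a minimizer $v_*$ with the least value of $\int(v-u)$ lies below every minimizer. In the same way there is a greatest minimizer $v^*$. Being unique, $v_*$ and $v^*$ are invariant under $O(8)\times O(8)$.

\emph{Polarization.} Let $\Pi$ be a half-space of the form $\{x\cdot\nu>h\}$ or $\{y\cdot\nu<h\}$, with $\nu\in\mathbb S^7$ and $h>0$. Let $\bar p$ denote the reflection of $p$ across $\partial\Pi$. Define
\[
 v^\Pi(p):=\max\{v(p),v(\bar p)\}\ \text{ for }p\in\Pi,\qquad v^\Pi(p):=\min\{v(p),v(\bar p)\}\ \text{ for }p\notin\Pi.
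\]
This operation preserves pointwise inequalities and fixes ordered functions. The kernel $|p-p'|^{-16-2s}$ decreases with the distance, so the two-point rearrangement inequality gives $\mathcal E_B[v^\Pi]\le\mathcal E_B[v]$ for balls $B$ centered on $\partial\Pi$. Thus $v\mapsto v^\Pi$ maps $\Ac_K$ into itself and, by \eqref{eq:limit}, does not increase $\D$. It also preserves $\int(v-u)$. Therefore it fixes $v_*$ and $v^*$.

So $v_*$ and $v^*$ satisfy $v(p)\ge v(\bar p)$ a.e.\ in $\Pi$, for each such $\Pi$. Their convolutions with a radially decreasing mollifier are $O(8)\times O(8)$-invariant and satisfy this inequality at every point of $\Pi$. Any two points on a ray of $\R^8$ are exchanged by one of these reflections, so the convolutions are ordered. Their upper limits provide ordered representatives of $v_*$ and $v^*$.

Since $\D[v_*]=\D[v^*]\le0$, Theorem~\ref{thm:deficit} gives $v_*=v^*=u$.
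\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U$ be given by \eqref{eq:U}. Then $\{u>0\}=\{\xi>-b\}$, which is (i).

Let $V\ne U$ be a competitor in $B_R^+$, and let $K=\sup_{B_R^+}U$. Replacing $V$ by $\min\{\max\{V,0\},K\}$ inside $B_R^+$ produces another competitor. This strictly lowers $\J_R$ unless it leaves $V$ unchanged. We may therefore assume that $V\ge0$ and that $\Phi:=V-U$ is bounded, so that $v:=V(\cdot,0)\in\Ac$. By \eqref{eq:flux},
\[
 \J_R[V]-\J_R[U]=\Bigl(\frac1{\kappa_s}\int z^{1-2s}|\nabla\Phi|^2-[v-u]^2\Bigr)+\D[v].
\]
The bracket is nonnegative, because the extension of \cite{CS} has the least energy among functions with a given trace. If $v=u$, the bracket is positive since $\Phi\ne0$. If $v\ne u$, then $\D[v]>0$ by Proposition~\ref{prop:general}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The free boundary of $U$ is the cone $\{\xi=-b\}\cup\{0\}$. It is smooth away from the origin and is not a hyperplane, so the origin is its only singular point.

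For $N>16$, extend $U$ as a function independent of $p''\in\R^{N-16}$. For almost every $p''$ with $|p''|<R$, a competitor in $B_R^+$ restricts to a competitor for $U$ in the half-ball of radius $(R^2-|p''|^2)^{1/2}$. Discard the derivatives in $p''$, apply Theorem~\ref{thm:main} on each slice, and integrate. This shows that the extension is a global minimizer. Its singular set is $\{0\}\times\R^{N-16}$.
\end{proof}

\appendix
\section{Hypergeometric identities}

Bateman's integral \cite{AF} states that, for $\beta-s>-1$,
\begin{equation}\label{eq:bateman}
 I^s\bigl[(1+\xi)^{\beta-s}P_j^{(\alpha+s,\beta-s)}\bigr]=\frac{\Gamma(j+\beta+1-s)}{\Gamma(j+\beta+1)}(1+\xi)^\beta P_j^{(\alpha,\beta)}.
\end{equation}
It can be checked by expanding both sides in powers of $1+\xi$. The Jacobi polynomials are orthogonal for the weight $(1-\xi)^\alpha(1+\xi)^\beta$, with squared norms
\begin{equation}\label{eq:norm}
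 \frac{2^{\alpha+\beta+1}\,\Gamma(j+\alpha+1)\,\Gamma(j+\beta+1)}{(2j+\alpha+\beta+1)\,j!\,\Gamma(j+\alpha+\beta+1)}.
\end{equation}
For $\zeta>0$,
\begin{equation}\label{eq:frac}
 \frac{D^s[\zeta^s(1+\zeta)^\gamma]}{\Gamma(1+s)}=\F(-\gamma,1+s;1;-\zeta)=(1+\zeta)^\gamma\,\F\Bigl(-\gamma,-s;1;\frac\zeta{1+\zeta}\Bigr).
\end{equation}
The first equality follows from the binomial series and analytic continuation, and the second is Pfaff's transformation. Finally, Euler's integral gives, for $0\le q<1$,
\begin{equation}\label{eq:euler}
 \frac{\mathrm d}{\mathrm dq}\F(-\gamma,-s;1;q)=\gamma s\,\F(1-\gamma,1-s;2;q)=\gamma s\int_0^1(1-qw)^{\gamma-1}\dd\beta_{1-s,1+s}(w).
\end{equation}

\begin{thebibliography}{99}\small
\bibitem{AC} H. W. Alt, L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).
\bibitem{AF} R. Askey, J. Fitch, Integral representations for Jacobi polynomials and some applications, \emph{J. Math. Anal. Appl.} 26 (1969).
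\bibitem{BS} F. Brock, A. Yu. Solynin, An approach to symmetrization via polarization, \emph{Trans. Amer. Math. Soc.} 352 (2000).
\bibitem{Cab} X. Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory, arXiv:1905.10790.
\bibitem{CRS} L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire, Variational problems with free boundaries for the fractional Laplacian, \emph{J. Eur. Math. Soc.} 12 (2010).
\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{CZ} H. Castro, A. Zuniga, Sharp weighted Hardy--trace inequalities for homogeneous magnetic potentials, arXiv:2611.03860.
\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, \emph{J. Differential Geom.} 109 (2018).
\bibitem{PW} M. del Pino, J. Wei, Minimality of the Simons cone and entire minimal graphs for the fractional perimeter, arXiv:2612.00928.
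\bibitem{DJ} D. De Silva, D. Jerison, A singular energy minimizing free boundary, \emph{J. Reine Angew. Math.} 635 (2009).
\bibitem{DR} D. De Silva, J.-M. Roquejoffre, Regularity in a one-phase free boundary problem for the fractional Laplacian, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).
\bibitem{DS} D. De Silva, O. Savin, Regularity of Lipschitz free boundaries for the thin one-phase problem, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{DSS} D. De Silva, O. Savin, Y. Sire, A one-phase problem for the fractional Laplacian: regularity of flat free boundaries, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 9 (2014).
\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, Minimizers for the thin one-phase free boundary problem, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, Stable cones in the thin one-phase problem, \emph{Amer. J. Math.} 146 (2024).
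\bibitem{Her} I. W. Herbst, Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$, \emph{Comm. Math. Phys.} 53 (1977).
\bibitem{Hong} G. Hong, The singular homogeneous solutions to one phase free boundary problem, \emph{Proc. Amer. Math. Soc.} 143 (2015).
\bibitem{JS} D. Jerison, O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{NP} M. Novaga, E. Paolini, Fractional minimality of the Simons cone for $s$ close to $1$, arXiv:2611.32338.
\bibitem{OA} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint (2026), github.com/openai/math.
\bibitem{Pal} G. Palatucci, A singular Lawson cone minimizing the fractional perimeter in dimension seven, arXiv:2611.33496.
\bibitem{Vol} H. Volkmer, Generalized ellipsoidal and sphero-conal harmonics, \emph{SIGMA} 2 (2006).
\bibitem{Yaf} D. Yafaev, Sharp constants in the Hardy--Rellich inequalities, \emph{J. Funct. Anal.} 168 (1999).
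\end{thebibliography}

\end{document}
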